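\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,natbib}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\ta}{\tilde a}
\newcommand{\tb}{\tilde b}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Censored Euler Schemes for Stochastic Heat Equations with Degenerate Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Population densities and gene frequencies are often described by stochastic heat equations whose noise variance vanishes at the boundary of the state space. Examples are super-Brownian motion and the stochastic Fisher--KPP equation. The noise coefficient is then not Lipschitz, so the usual error analysis of numerical schemes does not apply. Even uniqueness in law has mainly been obtained for special coefficients that admit a dual process. We study the explicit finite-difference scheme that propagates a signed latent field and censors it at the boundary inside the coefficients. For smooth variance and drift functions, its weak error is $O(h\log(1/h))$ in the mesh size~$h$, and the exponent one is optimal. If the variance is only continuous and semiconcave, the scheme still converges, and the equation has a unique solution in law. This covers non-negative solutions with noise coefficient $u^\gamma$ for all $0<\gamma<1/2$, as well as density-dependent branching rates. No duality is used.
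\end{abstract}

\section{Introduction}
\label{sec:intro}
A stochastic heat equation on the real line has the form
\begin{equation}
\label{spde}
\partial_t u\ =\ \tfrac12\,\partial_x^2u+b(u)+\sqrt{a(u)}\;\dot W,\qquad u(0,\cdot)=u_0,
\end{equation}
where $\dot W$ is space-time white noise. If $u$ is a population density, its range is $I=[0,\infty)$, whereas a gene frequency has the range $I=[0,1]$. In both cases, the variance function~$a$ vanishes at the finite endpoints of~$I$. The best known instances are $a(z)=z$, which gives the density of super-Brownian motion \citep{konno88,reimers89}, and the Wright--Fisher variance $a(z)=z(1-z)$ \citep{shiga88}. Powers $a(z)=z^{2\gamma}$ have also been studied intensively \citep{mueller92,shiga94}.

For Lipschitz $\sqrt a$, the numerical approximation of \eqref{spde} is well understood. With mesh size~$h$ and a time step of order~$h^2$, finite differences have strong order $1/2$ in~$h$ \citep{gyongy99}. For smooth coefficients, the weak order of standard discretizations is essentially twice the strong order \citep{debussche11,brehier18}. These results exclude the square-root singularity of the above examples. Moreover, an Euler step may leave~$I$, which has motivated special splitting methods \citep{pechenik99,dornic05}. As far as we know, no rate of convergence has been established for the explicit Euler scheme in this situation.

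Behind this gap lies a more basic one, because it is often not known whether \eqref{spde} determines the law of~$u$. Pathwise uniqueness holds if $\sqrt a$ is H\"older continuous of an order above $3/4$ \citep{mytnik11}. Below this threshold, uniqueness in law can fail for signed solutions \citep{mueller14}. For $I$-valued solutions, duality gives uniqueness in law in the two classical cases, for $a(z)=z^{2\gamma}$ with $1/2<\gamma<1$ \citep{mytnik98}, and for certain analytic coefficients \citep{athreya00}. More general drifts have been treated for Wright--Fisher noise \citep{mueller21,barnes24}. However, these methods depend on the algebraic form of~$a$. For $0<\gamma<1/2$, \citet{burdzy10} showed that pathwise uniqueness fails when an immigration term is added. To our knowledge, uniqueness in law of non-negative solutions has remained open in this range, also without immigration.

In this paper, both questions are answered by one argument. We consider the \emph{censored Euler scheme}, in which a latent field is allowed to leave~$I$, while the coefficients only see its projection onto~$I$. For a single square-root diffusion, this device is known as full truncation \citep{lord10}. We compare both the scheme and an arbitrary solution of \eqref{spde} with a lattice diffusion. The main point is that the second derivatives of the lattice semigroup can be bounded, uniformly in the mesh size, in terms of an \emph{upper} bound on~$a''$. No information on $a'$ or on the regularity of $\sqrt a$ is required.

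The class of equations is specified in Section~\ref{sec:class}. Section~\ref{sec:scheme} defines the scheme and states the main results, and Section~\ref{sec:lattice} presents the comparison on which they rest. Extensions and applications are discussed in Sections~\ref{sec:ext} and~\ref{sec:appl}, and Section~\ref{sec:concl} concludes. All proofs are collected in the appendix.

\section{The Class of Equations}
\label{sec:class}
Let $I=[0,\infty)$ or $I=[0,1]$, and let $u_0:\R\to I$ be bounded and continuous. The following condition is assumed throughout.
\begin{description}
\item[Condition A:] The functions $a:I\to[0,\infty)$ and $b:I\to\R$ are continuous, with $a(0)=0$ and $b(0)\ge0$. If $I=[0,1]$, then also $a(1)=0$ and $b(1)\le0$. For some $K>0$,
\[
\sqrt{a(z)}+|b(z)|\le K(1+z),
\]
the function $a(z)-Kz^2/2$ is concave, and $b(z)-Kz$ is non-increasing.
\end{description}
For the rate of convergence, we need more smoothness.
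\begin{description}
\item[Condition B:] In addition, $a,b\in C^3(I)$ with bounded derivatives of orders $1,2,3$, and $u_0$ is Lipschitz.
\end{description}
The smoothness refers to $a$ and not to $\sqrt a$, so $a(z)=z$ and $a(z)=z(1-z)$ are included.

Let $G_t$ be the $N(0,t)$ density. A \emph{solution} of \eqref{spde} is a continuous, adapted, $I$-valued random field on some filtered space $(\Omega,(\cF_t),P)$ carrying an $(\cF_t)$-white noise~$W$. It is required to satisfy $\sup_{t\le T,\,x\in\R}e^{-|x|}u(t,x)<\infty$ almost surely for every~$T$, and
\begin{align}
u(t,x)\ =\ (G_t*u_0)(x)&+\int_0^t\!\!\int G_{t-s}(x-y)\,b(u(s,y))\,dy\,ds\nonumber\\
&+\int_0^t\!\!\int G_{t-s}(x-y)\sqrt{a(u(s,y))}\;W(ds,dy).
\label{mild}
\end{align}
Such solutions are constructed by Lipschitz approximation and tightness, see \citet{shiga94}. Our results apply to every solution. We write $u_t=u(t,\cdot)$ and $\ip{v}{w}=\int vw\,dx$. By the stochastic Fubini theorem, \eqref{mild} implies the usual weak form of \eqref{spde} for test functions in $C_c^2(\R)$.

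Weak errors are measured by the functionals
\begin{equation}
\label{test}
F(v)\ =\ f\big(\ip{g_1(v)}{w_1},\ldots,\ip{g_m(v)}{w_m}\big).
\end{equation}
Here, $f\in C_b^3(\R^m)$, the $g_l\in C^3(I)$ have bounded derivatives of orders $1,2,3$, and the $w_l$ are Lipschitz with compact support. Already those with $g_l(z)=z$ determine the law of a random continuous function. For a lattice vector~$z$, we define $F^h(z)$ by replacing $\ip{g_l(v)}{w_l}$ with $h\sum_i g_l(z_i)\,w_l(ih)$. Constants below depend on~$F$ only through~$m$, the supports and Lipschitz constants of the~$w_l$, and bounds on $\|f\|_{C^3}$, on $|g_l(0)|$ and on the derivatives of the~$g_l$.

\section{Censored Euler Scheme}
\label{sec:scheme}

\subsection{Definition and Overshoot}
Fix $T>0$ and $\kappa\in(0,1)$. For a large integer~$n$, set
\[
\tau=T/n,\qquad h=\sqrt{\tau/\kappa},\qquad \ell=\log(1/h).
\]
We use the difference operators $\nabla z_i=z_{i+1}-z_i$ and $\Delta z_i=h^{-2}(z_{i+1}-2z_i+z_{i-1})$. Let $[z]$ denote the point of~$I$ closest to $z\in\R$, that is, $\max\{0,z\}$ or $\max\{0,\min\{1,z\}\}$. With independent standard normal variables $\xi_{k,i}$, the censored Euler scheme is given by $U^*_{0,i}=u_0(ih)$ and
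\begin{equation}
\label{scheme}
\begin{aligned}
U_{k,i}\ &=\ [U^*_{k,i}],\\
U^*_{k+1,i}\ &=\ U^*_{k,i}+\tau\big(\tfrac12\Delta U^*_{k,i}+b(U_{k,i})\big)+\sqrt{\kappa h\,a(U_{k,i})}\;\xi_{k,i},\qquad i\in\Z.
\end{aligned}
\end{equation}
The latent field $U^*$ is never reset, so the noise term remains centred. The output $F^h(U_n)$ depends on only $O(h^{-4})$ of the $\xi_{k,i}$.

Although there are of order $h^{-2}$ time steps, the overshoots of $U^*$ do not accumulate.

\begin{proposition}
\label{propOver}
Let $\Xi=\sqrt{12\ell}$. For small~$h$, there is a number $D=D_h\ge0$ with the following property. If all entries of~$z$ lie within distance~$D$ of~$I$, then so does
\[
z_i+s\tau\big(\tfrac12\Delta z_i+b([z_i])\big)+\sqrt{\kappa h\,a([z_i])}\;\xi\qquad\text{for all } i,\ s\in[0,1],\ |\xi|\le\Xi.
\]
One can take $D\le C\sqrt{h\ell}$ under Condition~A, and $D\le Ch\ell$ under Condition~B.
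\end{proposition}
This is shown in Appendix~\ref{appOver}.

\subsection{Weak Order and Uniqueness in Law}

\begin{theorem}
\label{thmRate}
Assume Condition~B. For every solution~$u$, every $F$ as in \eqref{test}, and all small~$h$,
\[
\big|E\,F^h(U_n)-E\,F(u_T)\big|\ \le\ C\,h\log(1/h).
\]
\end{theorem}

The exponent cannot be improved, even for super-Brownian motion.

\begin{proposition}
\label{propSharp}
Let $I=[0,\infty)$, $a(z)=z$, $b=0$ and $u_0\equiv1$. Then
\[
E\,U_{n,0}^2-E\,u(T,0)^2\ \ge\ \kappa h/4-o(h).
\]
Moreover, there is no $\delta>0$ for which Theorem~\ref{thmRate} holds with the bound $Ch^{1+\delta}$ and the same dependence of~$C$ on~$F$.
\end{proposition}

Without smoothness, we lose the rate but keep the convergence.

\begin{theorem}
\label{thmUnique}
Assume Condition~A. Then all solutions of \eqref{spde} with initial value~$u_0$ have the same law on $C([0,\infty)\times\R)$. Furthermore, $E\,F^h(U_n)\to E\,F(u_T)$ as $n\to\infty$ for every $F$ as in \eqref{test}.
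\end{theorem}

Both theorems are proved in Appendix~\ref{appThm}, and Proposition~\ref{propSharp} in Appendix~\ref{appSharp}.

\begin{remark}
The restriction to $I$-valued solutions matters. For $\gamma\le1/2$, the function $|z|^{2\gamma}$ is concave on $[0,\infty)$, but it is not semiconcave on~$\R$. Hence, Theorem~\ref{thmUnique} does not conflict with the non-uniqueness of signed solutions found by \citet{mueller14}.
\end{remark}

\section{Comparison with a Lattice Diffusion}
\label{sec:lattice}
We follow the classical route of inserting a process into the solution of a backward equation. It was used for uniqueness by \citet{stroock79}, and for weak errors by \citet{talay90}.

\subsection{Regular Coefficients}
A pair $\ta,\tb\in C^\infty([0,R])$ is called \emph{regular} if
\[
\ta>0\text{ on }(0,R),\quad \ta(0)=\ta(R)=0,\quad \ta'(0)>0>\ta'(R),\quad \tb(0)\ge0\ge\tb(R).
\]
We distinguish three positive bounds $K_1,K_2,K_3$ on such a pair:
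\begin{equation}
\label{Kbounds}
\ta''\le K_1,\ \ \tb'\le K_1;\qquad |\tb''|\le K_2;\qquad |\tb(0)|,\,|\ta^{(k)}|,\,|\tb^{(k)}|\le K_3\ \ (k=1,2,3).
\end{equation}
Its distance from $(a,b)$ is described by
\begin{equation}
\label{eps}
|a(z)-\ta(z)|\le\varepsilon_a(1+z)^3,\qquad |b(z)-\tb(z)|\le\varepsilon_b(1+z)^3\qquad\text{on }[0,R].
\end{equation}
If $I=[0,1]$, we always take $R=1$, and phrases such as ``for large~$R$'' are to be ignored.

\begin{lemma}
\label{lemApprox}
For all $\varepsilon_a,\varepsilon_b>0$ and all large~$R$, there is a regular pair satisfying \eqref{Kbounds} and \eqref{eps}, with $K_1,K_2,K_3$ not depending on~$R$. Under Condition~A, one can take $K_1=K+1$, and $K_2$ independent of~$\varepsilon_a$. Under Condition~B, one can take all three bounds independent of $\varepsilon_a$ and~$\varepsilon_b$.
\end{lemma}
The construction is given in Appendix~\ref{appApprox}.

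From now on, $C$ denotes constants that depend only on $a,b,u_0,\kappa,F$ and the time horizon. A constant $C_j$ may also depend on $K_1,\ldots,K_j$. None of them depends on $h$, on~$R$, or on the lattice size~$M$ introduced next.

\subsection{Derivatives of the Lattice Semigroup}
For $M\ge1/h$, regard $\Lambda=\{-2M,\ldots,2M-1\}$ as a cycle. We take $M$ so large that $F^h$ involves only sites $|i|\le M-5$. On the cube $[0,R]^\Lambda$, a regular pair defines the operator
\[
\cL\ =\ \sum_{i}\big(\tfrac12\Delta z_i+\tb(z_i)\big)\,\partial_i+\frac1{2h}\sum_i\ta(z_i)\,\partial_i^2.
\]
This is a generalized Kimura operator. Indeed, it has smooth coefficients and a diagonal second-order part, each diffusion coefficient is positive except for simple zeros on the two corresponding faces, and the drift points weakly inwards. For such an operator on a compact manifold with corners, the Cauchy problem with $C^\infty$ initial data has a solution that is $C^\infty$ up to the boundary and up to $t=0$ \citep[Chapters~10--11]{epstein13}.

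We may assume that $f$ and the $g_l$ are $C^\infty$, since they can be approximated locally uniformly by smooth functions with the same bounds. So let $V$ be the smooth solution of
\[
\partial_tV=\cL V,\qquad V(0,\cdot)=F^h.
\]
Subscripts of $V$ and $F^h$ denote partial derivatives in~$z$, and $\nabla,\Delta$ act on these subscripts. The supremum over the cube is written as $\|\cdot\|$. Finally, set
\[
\omega(t)=(t+h^2)^{-1/2},\qquad \lambda=\omega^2+\ell\,\omega^{3/2},\qquad
\Gamma_i=\tb'(z_i)V_i+\frac{\ta'(z_i)}{2h}V_{ii}.
\]

\begin{proposition}
\label{propDeriv}
The following bounds hold at every time $t\in[0,T]$.
\begin{itemize}
\item[(a)] $\displaystyle\sum_i\|V_i\|\le C_1,\qquad \sum_i\|V_{ii}\|\le C_2\,h\omega,\qquad \sum_{i,j}\|V_{iij}\|\le C_3\,h\omega$.
\item[(b)] $\displaystyle\sum_i\|\nabla V_i\|\le C_3\,h\omega,\qquad \max_r\sum_i\|V_{i,i+r+1}-V_{i,i+r}\|\le C_3\,h^2(\omega^2+\ell\omega)$.
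\item[(c)] Let $\rho\ge\sqrt h$, and let $z\in[0,R]^\Lambda$ and $e\in\R^\Lambda$ be random vectors with $Ez_i^2\le C$ and $E(\nabla z_i)^2+Ee_i^2\le C\rho^2$ for all~$i$. Then
\[
E\sum_i\big(|\nabla\Delta V_i(t,z)|+|\nabla\Gamma_i(t,z)|\big)\,|e_i|\ \le\ C_3\,\rho^2\lambda(t).
\]
\end{itemize}
\end{proposition}
See Appendix~\ref{appDeriv} for the proof.

\begin{remark}
Theorem~\ref{thmUnique} rests on the fact that the second bound in~(a) does not involve~$K_3$. Derivative bounds of this kind for finite-dimensional degenerate diffusions are due to \citet{ethier76,ethier78}. A qualitative relative for interacting diffusions is the preservation of convexity in \citet{cox96}. What is needed here is uniformity in~$h$, although $\cL$ contains the factor $1/h$. It holds because this factor only enters when two indices coincide, and two one-dimensional random walks coincide with probability $O(h\omega(t))$.
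\end{remark}

\subsection{Two Comparisons}
Let $\chi(x)=\max\{0,1-|x|\}$, and let $\varphi=\chi*\chi$ be the cubic B-spline. For a function $\psi$, put $\psi_i(x)=h^{-1}\psi(x/h-i)$. With the cutoff $\theta_i=\min\{1,\,2-|i|/M\}$, define
\[
\Psi(v)\ =\ V\Big(T,\ \big(\min\{R,\ \theta_i\ip{v}{\varphi_i}\}\big)_{i\in\Lambda}\Big).
\]
This bounded functional does not depend on the choice of a solution. In the next two statements, we assume Condition~A together with \eqref{Kbounds} and \eqref{eps}.

\begin{proposition}
\label{propSPDE}
For every solution~$u$ and every $s\ge0$,
\[
\limsup_{M\to\infty}\ \limsup_{R\to\infty}\ E\,\big|E\big(F(u_{s+T})\,|\,\cF_s\big)-\Psi(u_s)\big|\ \le\ C_1\varepsilon_b+C_2\varepsilon_a+C_3\,h\ell.
\]
\end{proposition}

\begin{proposition}
\label{propEuler}
For small~$h$ and all sufficiently large $M$ and $R$,
\[
\big|E\,F^h(U_n)-\Psi(u_0)\big|\ \le\ C_1\varepsilon_b+C_2\varepsilon_a+C_3\,(h\ell+D+\delta_h).
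\]
Here, $\delta_h\to0$ as $h\to0$, and $\delta_h\le Ch$ if $u_0$ is Lipschitz.
\end{proposition}
These propositions are proved in Appendices~\ref{appSPDE} and~\ref{appEuler}.

\section{Possible Extensions}
\label{sec:ext}
Several questions are not answered by our results. First, a logarithmic factor separates Theorem~\ref{thmRate} from the order~$h$ in Proposition~\ref{propSharp}. It arises from the Gaussian tails in Proposition~\ref{propOver} and from $\int_0^T\lambda\,dt$, and we do not know whether it can be removed.

Second, Theorem~\ref{thmUnique} gives no rate. Tracking the dependence of $C_3$ on $\varepsilon_a$ should give one for H\"older continuous~$a$, but probably not the optimal one.

Third, Condition~A excludes $a(z)=z^{2\gamma}$ with $1/2<\gamma<1$, since $a''$ is then unbounded from above. For these powers, uniqueness in law is known from \citet{mytnik98}, and a proof covering both ranges would be of interest. Pathwise uniqueness is not addressed here.

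\section{Applications}
\label{sec:appl}

\subsection{Power-Law Noise}
For $0<\gamma<1/2$, the function $a(z)=z^{2\gamma}$ is concave on $I=[0,\infty)$, so Condition~A holds for every constant drift $b\equiv c\ge0$. By Theorem~\ref{thmUnique}, the non-negative solution of
\[
\partial_tu\ =\ \tfrac12\,\partial_x^2u+c+u^\gamma\,\dot W
\]
is unique in law for every bounded continuous $u_0\ge0$. Its distribution at time~$T$ can be computed by \eqref{scheme}.

\subsection{Density-Dependent Branching}
Let $a(z)=z\,r(z)$, where $r\ge0$ is the branching rate at population density~$z$. Suppose that $r\in C^3$, and that $r$ and $(1+z)\,r^{(k)}(z)$, $k=1,2,3$, are bounded. Then $a$ meets the requirements of Condition~B. Hence, uniqueness in law holds for every Lipschitz drift with $b(0)\ge0$. If $b$ and $u_0$ also satisfy Condition~B, the scheme has weak order one up to the logarithm. The rate~$r$ need not be analytic or close to a constant.

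\subsection{Gene Frequencies}
The stochastic Fisher--KPP equation with selection and mutation has $I=[0,1]$,
\[
a(z)=\sigma^2z(1-z),\qquad b(z)=s\,z(1-z)+m_0(1-z)-m_1z,
\]
where $m_0,m_1\ge0$. For Lipschitz~$u_0$, Theorem~\ref{thmRate} applies, for example to the local heterozygosity $\ip{u_T(1-u_T)}{w}$. Theorem~\ref{thmUnique} also covers the variances $\big(z(1-z)\big)^{2\gamma}$ with $0<\gamma<1/2$.

\section{Conclusions}
\label{sec:concl}
Censoring the arguments of the coefficients is enough to make the explicit Euler scheme work for stochastic heat equations with degenerate noise. For smooth variance functions, it attains the optimal weak order one up to a logarithm. The underlying bound on second derivatives requires only semiconcavity of the variance, and it yields uniqueness in law for a class that includes the noise coefficients $u^\gamma$ with $0<\gamma<1/2$. Optimal rates for such rough coefficients remain a topic for future work.

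\appendix\small

\section{Appendices}

\subsection{Kernel and Moment Bounds}
\label{appMom}
We write $|\cdot|_p$ for sequence norms and $\|\cdot\|_p$ for $L^p(P)$ norms. Let $p_t$ be the kernel of $e^{t\Delta/2}$ on~$\Lambda$, and let $Q=\mathrm{Id}+\tau\Delta/2$. The latter is the transition matrix of a lazy simple random walk. The standard random walk estimates give, for $t\le T$,
\begin{equation}
\label{kernel}
|p_t|_\infty+|\nabla p_t|_1\le Ch\,\omega(t),\qquad |\nabla p_t|_\infty+h^2|\Delta p_t|_1\le Ch^2\omega(t)^2.
\end{equation}
The same bounds hold for the kernel of $Q^j$ with $t=j\tau$, on $\Lambda$ and on~$\Z$.

On $[0,T]$, we have $1/C\le\omega\le1/h$. Put $\rho(t)=\sqrt h+h\,\omega(t)$, and let $\star$ denote convolution in time. Splitting the integrals at their midpoints gives
\begin{equation}
\label{conv}
\omega\star\omega\le C,\qquad \omega^2\star\omega^r\le C\ell\,\omega^r\ \ \big(r=1,\tfrac32\big),\qquad \int_0^T\rho(t)^2\lambda(T-t)\,dt\le Ch\ell.
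\end{equation}
We use Gronwall's lemma in the following form. If a bounded function $y\ge0$ satisfies $y\le A\omega+c\,\omega\star y$, then $y\le c'A\omega$, where $c'$ depends only on $c$ and~$T$. This follows by iterating once and applying the classical lemma. The same holds with $A\omega$ replaced by~$A$, and also for the kernel $t^{-1/2}$.

\begin{lemma}
\label{lemMom}
Let $p\ge2$. The following bounds hold on bounded time intervals.
\begin{itemize}
\item[(i)] Every solution satisfies $\|u(t,x)\|_p\le C$, and $\|u(t,x)-u(t,y)\|_2\le C\rho(t)$ for $|x-y|\le8h$.
\item[(ii)] The scheme satisfies $\|U^*_{k,i}\|_p\le C$ and $\|\nabla U^*_{k,i}\|_2\le C\rho(k\tau)$. This remains true on~$\Lambda$, for any initial vector bounded by $\sup u_0$, and for independent centred $\xi_{k,i}$ with uniformly bounded $p$th moments.
\item[(iii)] Let $Y$ be the diffusion with generator~$\cL$, started from a random vector~$z$ as in Proposition~\ref{propDeriv}(c). Then $\|\nabla Y_i(t)\|_2\le C_3\,\rho$.
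\end{itemize}
\end{lemma}

The diffusion in~(iii) is the strong solution of
\[
dY_i=\big(\tfrac12\Delta Y_i+\tb(Y_i)\big)\,dt+\sqrt{\ta(Y_i)/h}\;dB_i.
\]
It exists by the theorem of \citet{yamada71}, since the drift is Lipschitz and the noise is diagonal and $\frac12$-H\"older. It stays in the cube because, on each face, the normal noise vanishes and the drift points weakly inwards.

To prove~(i), let $m(t,x)$ be the squared $L^p$ norm of $u(t,x)$ restricted to the event $\{\sup_{s\le t,\,y}e^{-|y|}u(s,y)\le N\}$. Applying the Burkholder and Minkowski inequalities to \eqref{mild} yields
\[
m(t,x)\le C+C\int_0^t\!\!\int\big(G_{t-s}^2+G_{t-s}\big)(x-y)\;m(s,y)\,dy\,ds.
\]
For fixed~$x_0$, the function $\bar m(t)=\sup_xe^{-2|x-x_0|}m(t,x)$ is bounded and satisfies $\bar m(t)\le C+C\int_0^t(t-s)^{-1/2}\bar m(s)\,ds$. So $m(t,x_0)\le C$ uniformly in $N$ and~$x_0$, and we let $N\to\infty$. The three terms of \eqref{mild} then contribute at most $Ch\omega(t)$, $Ch$ and $C\sqrt h$ to the increment. Here we used
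\[
\|G_s(x-\cdot)-G_s(y-\cdot)\|_{L^1}\le Ch\,\omega(s),\qquad \int_0^\infty\|G_s(x-\cdot)-G_s(y-\cdot)\|_{L^2}^2\,ds\le Ch.
\]

For~(ii), write
\begin{equation}
\label{dmild}
U^*_k=Q^kU^*_0+\sum_{j<k}Q^{k-1-j}\Big(\tau\,b(U_j)+\sqrt{\kappa h\,a(U_j)}\;\xi_j\Big).
\end{equation}
By \eqref{kernel}, $h|Q^j|_2^2\le C\tau\,\omega(j\tau)$. So the same inequalities and Gronwall's lemma bound $\sup_i\|U^*_{k,i}\|_p^2$. The gradient bound follows from
\[
|\nabla Q^k|_1\le Ch\,\omega(k\tau),\qquad \tau\sum_{j<n}|\nabla Q^j|_1\le Ch,\qquad h\sum_{j<n}|\nabla Q^j|_2^2\le Ch.
\]

For~(iii), the mild form of $Y$ with kernel~$p_t$ gives $\|Y_i(t)\|_2\le C_3$ in the same way. The initial value contributes $\|(p_t\nabla z)_i\|_2\le C\rho$ to the gradient. The drift and the noise contribute at most $C_3\sqrt h$, because $\int_0^T|\nabla p_s|_1\,ds\le Ch$ and $h^{-1}\int_0^T|\nabla p_s|_2^2\,ds\le Ch$.

\subsection{Proof of Proposition~\ref{propOver}}
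\label{appOver}
We treat the endpoint~0. The endpoint~1 is symmetric, and for $I=[0,1]$ one takes the larger of the two values of~$D$. Choose
\[
D\ \ge\ \frac1{1-\kappa}\,\sup_{y\in I}\Big(\tau\,b(y)^-+\Xi\sqrt{\kappa h\,a(y)}-(1-\kappa)y\Big),
\]
where $b^-=\max\{0,-b\}$. The linear part of the update is the convex combination
\[
(1-s\kappa)z_i+\tfrac12s\kappa\,(z_{i-1}+z_{i+1}).
\]
If $z_i\le0$, there is no noise and $b(0)\ge0$, so the update is at least~$-D$. If $z_i>0$, put $y=[z_i]\le z_i$. Then the update is at least
\[
(1-\kappa)y-\kappa D-\tau\,b(y)^--\Xi\sqrt{\kappa h\,a(y)}\ \ge\ -D.
\]
Under Condition~A, the supremum is at most $K(\tau+\Xi\sqrt h)$ as soon as this number is below $1-\kappa$. Under Condition~B, we have $a(y)+b(y)^-\le Cy$, so the supremum is at most $C\,\Xi^2h$ for small~$h$.

\subsection{Proof of Lemma~\ref{lemApprox}}
\label{appApprox}
Let $S_\nu g(z)=E\,g(X/\nu)$, where $X$ is binomial with parameters $(\nu,z)$ if $I=[0,1]$, and Poisson with mean $\nu z$ if $I=[0,\infty)$. These are the Bernstein and Sz\'asz operators. They produce smooth functions, and they preserve non-negativity and the values at the endpoints. The derivative $(S_\nu g)^{(k)}$ is an average of $k$th difference quotients of~$g$ with step $1/\nu$, multiplied by a factor in $[0,1]$. Hence, the one-sided bounds of Condition~A and the derivative bounds of Condition~B carry over. For continuous $g$ of at most linear growth, $(S_\nu g-g)/(1+z)^3\to0$ uniformly as $\nu\to\infty$.

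If $I=[0,1]$, take $\ta=S_\nu a+\eta z(1-z)$ and $\tb=S_{\nu'}b$. Here, $\nu$ and a small $\eta\in(0,1]$ are chosen according to~$\varepsilon_a$, and $\nu'$ according to~$\varepsilon_b$.

Now let $I=[0,\infty)$. Under Condition~A, first replace $a$ by $\min\{a,N\}$ and $b$ by $\max\{-N',\min\{b,N'\}\}$. This preserves Condition~A. By the growth bound, it costs at most $\varepsilon_a/2$ and $\varepsilon_b/2$ in \eqref{eps} if $N$ and $N'$ are large. Under Condition~B, omit this step. In both cases, $S_\nu a$ and $S_{\nu'}b$ have bounded derivatives of orders $1,2,3$. Set
\[
\ta=(S_\nu a+\eta z)(1-z/R),\qquad \tb=(S_{\nu'}b)\,(1-z/R).
\]
This pair is regular. The factor $1-z/R$ changes the functions by $O\big((1+z)^2/R\big)$, so \eqref{eps} holds for suitable $\nu,\nu',\eta$ and large~$R$. The product rule gives \eqref{Kbounds} uniformly in $R\ge1$. Under Condition~A, it gives $\ta'',\tb'\le K+O(1/R)$, and $\tb$ does not depend on~$\varepsilon_a$. Under Condition~B, the bounds do not depend on $\nu,\nu',\eta$.

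\subsection{Proof of Proposition~\ref{propDeriv}}
\label{appDeriv}
Let $\bi=(i_1,\ldots,i_k)$ with $1\le k\le3$, and let $\Delta^{(l)}$ act on the $l$th index. Differentiating $\partial_tV=\cL V$ gives
\begin{align}
\partial_tV_\bi\ =\ \cL V_\bi&+\sum_{l=1}^k\Big(\tfrac12\Delta^{(l)}V_\bi+\tb'(z_{i_l})V_\bi+\frac{\ta'(z_{i_l})}{2h}\,\partial_{i_l}V_\bi\Big)\nonumber\\
&+\sum_J\Big(\tb^{(|J|)}(z_j)\,\partial_j+\frac{\ta^{(|J|)}(z_j)}{2h}\,\partial_j^2\Big)V_{\bi\setminus J}.
\label{diffeq}
\end{align}
The last sum runs over the sets $J\subset\{1,\ldots,k\}$ with $|J|\ge2$ on which $i_l$ takes a common value~$j$. The tuple $\bi\setminus J$ is obtained by deleting these entries. For $|J|=2$, we have $\partial_j^2V_{\bi\setminus J}=V_\bi$.

\paragraph{Part (a).}
Put $v_k(t,\bi)=\|V_\bi(t,\cdot)\|$, which is Lipschitz in~$t$. Choose a sign and a point of the cube at which $w=\pm V_\bi(t,\cdot)$ attains the value $v_k(t,\bi)$. We claim that, at this point,
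\begin{equation}
\label{maxpr}
\cL w+\sum_l\frac{\ta'(z_{i_l})}{2h}\,\partial_{i_l}w\ \le\ 0.
\end{equation}
Consider each coordinate~$j$ separately. If $0<z_j<R$, then $\partial_jw=0$ and $\partial_j^2w\le0$. If $z_j=0$, the second-order term vanishes and $\partial_jw\le0$, while $\Delta z_j$, $\tb(0)$ and $\ta'(0)$ are non-negative. If $z_j=R$, the second-order term vanishes again and all these signs are reversed. This proves \eqref{maxpr}.

Wherever $v_k$ is differentiable in~$t$, its derivative equals $\pm\partial_tV_\bi$ at the chosen point. Since $w\ge0$ there, the terms $\tb'w$ and $\ta''w$ are at most $K_1w$. The off-diagonal entries of $\Delta$ are non-negative. So for almost all~$t$,
\begin{equation}
\label{ineq}
\partial_tv_k\ \le\ \Big(\tfrac12\sum_l\Delta^{(l)}+kK_1\Big)v_k+s_k,
\end{equation}
where $s_k\ge0$ bounds the last sum in \eqref{diffeq}. Explicitly, $s_1=0$ and
\[
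s_2(i,j)=\mathbf 1_{\{i=j\}}\Big(\frac{K_1}{2h}\,v_2(i,i)+K_2\,v_1(i)\Big).
\]
Let $N_k=\sum_\bi v_k(\bi)$ and, for $k\ge2$, $d_k=h^{-1}\sum_{\bi:\,i_1=i_2}v_k(\bi)$. By the symmetry of~$v_k$,
\begin{equation}
\label{sources}
|s_2|_1\le K_1d_2+K_2N_1,\qquad |s_3|_1\le 2K_1d_3+3K_2N_2+K_3(d_2+N_1).
\end{equation}

The form of $F^h$ gives $N_k(0)\le C$. By \eqref{kernel}, $\sum_ip_t(i-j)\,p_t(i-j')\le Ch\,\omega(t)$ for all $j,j'$. Variation of constants in \eqref{ineq}, with the non-negative kernel $e^{kK_1t}p_t^{\otimes k}$, therefore yields
\[
N_k(t)\le C_1\Big(1+\int_0^t|s_k|_1\Big),\qquad d_k\le C_1\big(\omega+\omega\star|s_k|_1\big).
\]
Thus $N_1\le C_1$. By \eqref{sources} and Gronwall's lemma, we obtain in turn $d_2\le C_2\omega$, $N_2\le C_2$ and $d_3\le C_3\omega$. This is part~(a).

We record two further consequences of \eqref{ineq}. First,
\begin{equation}
\label{vone}
v_1(t,\cdot)\le e^{K_1t}\,p_t\,v_1(0,\cdot).
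\end{equation}
Second, for fixed~$h$, the system \eqref{ineq} for $k=1,2$ has bounded coefficients and only nearest-neighbour couplings, and $F^h$ depends on a fixed finite set of sites. Summing it against the weight $e^{|i_1|}$ and applying the classical Gronwall lemma gives
\begin{equation}
\label{tail}
\sum_ie^{|i|}\,\|V_i\|+\sum_{i,j}e^{|i|}\,\|V_{ij}\|\ \le\ c(h)\qquad\text{on }[0,T],
\end{equation}
with $c(h)$ independent of $M$ and~$R$.

\paragraph{Part (b).}
For $k=1,2$, let $\Gamma_\bi$ collect all terms on the right of \eqref{diffeq} other than $\cL V_\bi$ and the Laplacians. For $k=1$, this agrees with the earlier definition. Part~(a) and $N_2\le C_2$ imply $\sum_\bi\|\Gamma_\bi\|\le C_3\omega$. Applying It\^o's formula to $p_s^{\otimes k}V_\cdot(t-s,Y(s))$, we get
\begin{equation}
\label{FK}
V_\bi(t,z)=E_z\Big(\big(p_t^{\otimes k}F^h_\cdot(Y(t))\big)_\bi+\int_0^t\big(p_s^{\otimes k}\Gamma_\cdot(t-s,Y(s))\big)_\bi\,ds\Big).
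\end{equation}
Differences in the indices can be put on the kernels. For $k=1$, \eqref{kernel} gives
\[
\sum_i\|\nabla V_i\|\le C_3h\,(\omega+\omega\star\omega).
\]
For $k=2$, we use $\sum_ip_s(i-j)\,|\nabla p_s(i+r-j')|\le Ch^2\omega(s)^2$. This bounds the second sum in~(b) by $C_3h^2(\omega^2+\omega^2\star\omega)$. Now apply \eqref{conv}.

\paragraph{Part (c).}
By~(b) with $r=0$ and $r=-1$, and since $h\omega\le1$,
\[
h^{-1}\sum_j\|V_{j+1,j+1}-V_{jj}\|\ \le\ C_3h\,(\omega^2+\ell\omega)\ \le\ C_3\sqrt h\,\omega^{3/2}.
\]
Together with (a) and~(b), this shows that
\[
|\nabla\Gamma_j(t,y)|\le\alpha_j(t)\big(\sqrt h+|\nabla y_j|\big),\qquad \sum_j\alpha_j(t)\le C_3\,\omega(t)^{3/2},
\]
for weights $\alpha_j(t)$ that do not depend on~$y$. The Cauchy--Schwarz inequality gives the claimed bound for $\nabla\Gamma$. In the same way, $|\nabla F^h_j(y)|\le\alpha_j'\,(h+|\nabla y_j|)$ with $\sum_j\alpha'_j\le C$.

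Start $Y$ from~$z$, with Brownian motions independent of $(z,e)$. By Lemma~\ref{lemMom}(iii),
\[
E\big(\sqrt h+|\nabla Y_j(s)|\big)|e_i|\le C_3\rho^2\qquad\text{for all } i,j,s.
\]
Apply $\nabla\Delta$ to \eqref{FK} with $k=1$, putting $\Delta$ on the kernel and $\nabla$ on $F^h_\cdot$ and $\Gamma_\cdot$. By \eqref{kernel} and \eqref{conv},
\[
E\sum_i|\nabla\Delta V_i(t,z)|\,|e_i|\ \le\ C_3\rho^2\big(\omega^2+\omega^2\star\omega^{3/2}\big)(t)\ \le\ C_3\rho^2\lambda(t).
\]

\subsection{Proof of Proposition~\ref{propSPDE}}
\label{appSPDE}
Let $z(t)$ be a continuous semimartingale in the cube, with drift $\mu_i\,dt$ and covariation $c_{ij}\,dt$. By It\^o's formula, $V(T-t,z(t))$ has the drift $\cE\,dt$, where
\begin{equation}
\label{defect}
\cE=\sum_iV_i\big(\mu_i-\tfrac12\Delta z_i-\tb(z_i)\big)+\frac12\sum_i\Big(\sum_jV_{ij}\,c_{ij}-V_{ii}\,\frac{\ta(z_i)}h\Big).
\end{equation}
All derivatives of $V$ are evaluated at $(T-t,z(t))$.

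Move the time origin to~$s$. Lemma~\ref{lemMom}(i) remains valid, because $\rho$ is decreasing. We apply \eqref{defect} to $z_i(t)=\theta_i\ip{u_t}{\varphi_i}$, up to the first time~$\zeta$ at which $u$ exceeds~$R$ somewhere on $|x|\le(2M+3)h$. Before~$\zeta$, all integrands are bounded. For fixed~$M$, continuity of~$u$ gives $P(\zeta\le T)\to0$ as $R\to\infty$. Since $|V|\le\sup|f|$, the expectation in the proposition is at most
\begin{equation}
\label{three}
E\,\big|F(u_T)-F^h(z(T))\big|+E\int_0^{T\wedge\zeta}|\cE|\,dt+C\,P(\zeta\le T).
\end{equation}

Each $\varphi_i$ is a probability density, and $\sum_i\varphi_i=1/h$. For $|i|\le M$ and a function~$g$ with bounded second derivative, Taylor's formula gives
\begin{equation}
\label{jensen}
\big|\ip{g(u_t)}{\varphi_i}-g(z_i)\big|\le\sup|g''|\cdot\ip{(u_t-z_i)^2}{\varphi_i}.
\end{equation}
The last factor has expectation at most $C\rho(t)^2$. Writing $\ip{g_l(u_T)}{w_l}=h\sum_i\ip{w_l\,g_l(u_T)}{\varphi_i}$ and using that $w_l$ is Lipschitz, we see that the first term of \eqref{three} is at most $Ch$.

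We turn to~$\cE$. For fixed~$h$, the factors that multiply $V_i$ and $V_{ij}$ have bounded expectations, uniformly in $i,j,M,R$. By \eqref{tail}, the terms with $|i|>M-5$ therefore vanish as $M\to\infty$, uniformly in~$R$. For $|i|\le M-5$, the cutoff is inactive, and
\[
\mu_i=\tfrac12\ip{u_t}{\varphi_i''}+\ip{b(u_t)}{\varphi_i},\qquad c_{ij}=\ip{a(u_t)}{\varphi_i\varphi_j}.
\]
We bound the expected absolute values of three contributions on the event $\{t<\zeta\}$.

\emph{The Laplacian.} We have $\varphi_i''=\Delta\chi_i$. The integer translates of $\chi-\varphi$ sum to zero, so
\[
\psi(x)=\sum_{j\ge0}(\chi-\varphi)(x-j)
\]
is supported in $[-2,1]$, and $\chi_i-\varphi_i=\psi_i-\psi_{i+1}$. Moreover, $\int\psi=-\int x(\chi-\varphi)(x)\,dx=0$. Hence, $e_i=\ip{u_t}{\psi_i}$ satisfies $\|e_i\|_2\le C\rho(t)$, and
\[
\ip{u_t}{\varphi_i''}-\Delta z_i=-\Delta\nabla e_i.
\]
Restrict $e$ to $\Lambda$ and extend the sum to the whole cycle. By \eqref{tail}, the added terms again vanish as $M\to\infty$. Summation by parts gives
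\[
\Big|\sum_iV_i\,\Delta\nabla e_i\Big|\le\sum_i|\nabla\Delta V_i|\,|e_{i+1}|.
\]
Thanks to the cutoff, $\|\nabla z_i\|_2\le C\rho(t)+C/M\le C\rho(t)$ on the whole cycle. So Proposition~\ref{propDeriv}(c), with $z$ and $e$ set to zero on $\{t\ge\zeta\}$, bounds this contribution by $C_3\rho(t)^2\lambda(T-t)$.

\emph{The drift.} By \eqref{eps}, \eqref{jensen} and Proposition~\ref{propDeriv}(a), the sum $\sum_iV_i\big(\ip{b(u_t)}{\varphi_i}-\tb(z_i)\big)$ contributes at most $C_1\varepsilon_b+C_3\rho(t)^2$.

\emph{The noise.} Since $\sum_jc_{ij}=h^{-1}\ip{a(u_t)}{\varphi_i}$, the second bracket in \eqref{defect} equals
\[
\frac{V_{ii}}h\big(\ip{a(u_t)}{\varphi_i}-\ta(z_i)\big)+\sum_{j:\,|j-i|\le3}(V_{ij}-V_{ii})\,c_{ij}.
\]
After summing over~$i$, the first part contributes at most $\big(C_2\varepsilon_a+C_3\rho(t)^2\big)\,\omega(T-t)$. As $Ec_{ij}\le C/h$, Proposition~\ref{propDeriv}(b) bounds the second part by $C_3h\,\lambda(T-t)$.

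Integrating these bounds over $t\in[0,T]$ and using \eqref{conv} finishes the proof.

\subsection{Proof of Proposition~\ref{propEuler}}
\label{appEuler}
Write $\xi_{k,i}=B_{k,i}(1)$ with independent Brownian motions $B_{k,i}$. Let $\beta_{k,i}$ be $B_{k,i}$ stopped on hitting $\pm\Xi$. Each one is stopped by time~1 with probability at most $2e^{-\Xi^2/2}=2h^6$.

Run the scheme on the cycle~$\Lambda$, with initial values $\theta_iu_0(ih)$ and noise variables $\beta_{k,i}(1)$. For large~$M$, the cutoff does not affect the domain of dependence of $F^h(U_n)$. This domain contains $O(h^{-4})$ noise variables, so $E\,F^h(U_n)$ changes by at most $Ch^2$. In the rest of this proof, $U^*$ and $U$ refer to the modified scheme.

Let $q=1/(1+2D)$. For $t=(k+s)\tau$ with $s\in[0,1]$, put $y=q\,(U_k^*+D)$ and $z(t)=y+\eta+\eta'$, where
\[
\eta_i=s\tau\big(\tfrac12\Delta y_i+q\,b(U_{k,i})\big),\qquad \eta_i'=q\sqrt{\kappa h\,a(U_{k,i})}\;\beta_{k,i}(s).
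\]
This is a continuous interpolation of the vectors $q\,(U^*_k+D)$. By Proposition~\ref{propOver}, its entries lie in~$I$, also if some $\eta_i'$ is replaced by zero. As the noise is bounded, all these values and the $U_{k,i}$ have a deterministic bound for fixed~$h$. So they lie in $[0,R]$ for large~$R$. We have $|U_{k,i}-y_i|\le2D(1+|U^*_{k,i}|)$, and Lemma~\ref{lemMom}(ii) gives
\begin{equation}
\label{etabound}
\|\nabla y_i\|_2+\|\nabla z_i(t)\|_2+\|\eta_i\|_2\le C\rho(t),\qquad \|\eta_i'\|_2\le C\sqrt h.
\end{equation}

In \eqref{defect}, we now have $\mu_i=\frac12\Delta y_i+q\,b(U_{k,i})$ and $c_{ij}=0$ for $i\ne j$. Furthermore, $hc_{ii}=q^2a(U_{k,i})$ until $\beta_{k,i}$ is stopped, and $c_{ii}=0$ afterwards. Hence, by \eqref{eps},
\[
E\,|q\,b(U_{k,i})-\tb(y_i)|\le C\varepsilon_b+C_3D,\qquad E\,|hc_{ii}-\ta(y_i)|\le C\varepsilon_a+C_3(D+h).
\]
Expand $\ta(y_i)$ and $\tb(y_i)$ to first order around $z_i(t)$, and move $\Delta$ onto $V_i$ by summation by parts. With $H_i=\frac12\Delta V_i+\Gamma_i$, this gives
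\[
\cE=-\sum_iH_i\,(\eta_i+\eta_i')+\cE'.
\]
By \eqref{etabound} and Proposition~\ref{propDeriv}(a), the remainder satisfies
\[
E|\cE'|\le C_1\varepsilon_b+\big(C_2\varepsilon_a+C_3D+C_3\rho(t)^2\big)\,\omega(T-t).
\]

\emph{The term with $\eta$.} We have $\eta_i=\frac12s\kappa\,(\nabla y_i-\nabla y_{i-1})+s\tau q\,b(U_{k,i})$. After summation by parts, Proposition~\ref{propDeriv}(c) with $e=\nabla y$ bounds the contribution of the first part by $C_3\rho(t)^2\lambda(T-t)$. By Proposition~\ref{propDeriv}(a) and~(b), the second part contributes at most
\[
C\tau\sum_i\|H_i\|\le C_3h\,\omega(T-t).
\]

\emph{The term with $\eta'$.} Let $z^{(i)}$ be $z(t)$ with $\eta_i'$ replaced by zero. Given all other Brownian motions, $z^{(i)}$ is fixed and $\eta'_i$ is centred. So $E\big(H_i(z^{(i)})\,\eta_i'\big)=0$, and the mean value theorem gives
\[
\big|E\big(H_i(z(t))\,\eta_i'\big)\big|\le\|\partial_iH_i\|\cdot E(\eta'_i)^2\le Ch\,\|\partial_iH_i\|.
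\]
Here,
\[
\partial_iH_i=\frac{V_{i,i+1}-2V_{ii}+V_{i,i-1}}{2h^2}+\tb''V_i+\tb'V_{ii}+\frac{\ta''V_{ii}+\ta'V_{iii}}{2h}.
\]
Thus, Proposition~\ref{propDeriv}(a) and~(b) yield $\sum_i\|\partial_iH_i\|\le C_3\lambda(T-t)$.

Integrating over~$t$ and using \eqref{conv}, we arrive at
\[
\big|E\,F^h(z(T))-V(T,z(0))\big|\le C_1\varepsilon_b+C_2\varepsilon_a+C_3(h\ell+D).
\]
At the terminal time, $E|F^h(z(T))-F^h(U_n)|\le CD$. At the initial time, \eqref{vone} gives
\[
|V(T,z(0))-\Psi(u_0)|\le C_1D+C_1\sum_i\big(p_Tv_1(0,\cdot)\big)_i\,\big|\ip{u_0}{\varphi_i}-u_0(ih)\big|.
\]
The weights in this sum have total mass at most~$C$, so the sum is at most $Ch$ for Lipschitz~$u_0$. By Chebyshev's inequality, their mass on $|ih|>L$ is at most $C/L^2$. As $u_0$ is bounded and locally uniformly continuous, the sum tends to zero with~$h$ in any case, uniformly in $M$ and~$R$.

\subsection{Proof of Theorems~\ref{thmRate} and~\ref{thmUnique}}
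\label{appThm}
Take the regular pairs from Lemma~\ref{lemApprox}. Combining Proposition~\ref{propSPDE} for $s=0$ with Proposition~\ref{propEuler}, we obtain for every solution
\[
\big|E\,F^h(U_n)-E\,F(u_T)\big|\ \le\ C_1\varepsilon_b+C_2\varepsilon_a+C_3\,(h\ell+D+\delta_h).
\]
Under Condition~B, the constants do not depend on $\varepsilon_a,\varepsilon_b$, and $D+\delta_h\le Ch\ell$. Letting $\varepsilon_a,\varepsilon_b\to0$ proves Theorem~\ref{thmRate}.

Under Condition~A, $C_2$ does not depend on~$\varepsilon_a$, and $C_1$ depends on neither $\varepsilon_a$ nor~$\varepsilon_b$. Let first $h\to0$, then $\varepsilon_a\to0$, and finally $\varepsilon_b\to0$. This proves the convergence in Theorem~\ref{thmUnique}.

For uniqueness, let $u$ and $u'$ be solutions with initial value~$u_0$, and let $0=t_0<t_1<t_2<\cdots$. Suppose that $(u_{t_0},\ldots,u_{t_k})$ and $(u'_{t_0},\ldots,u'_{t_k})$ have the same law, which is true for $k=0$. Put $s=t_k$ and $T=t_{k+1}-t_k$, and fix $F$ and $\varepsilon>0$. Choose $\varepsilon_b,\varepsilon_a,h,M,R$, in this order, such that the expectation in Proposition~\ref{propSPDE} is below~$\varepsilon$ for both solutions. The functional $\Psi$ is the same for both.

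For measurable $\Phi$ with $|\Phi|\le1$, the induction hypothesis shows that $\Phi(u_{t_0},\ldots,u_{t_k})\,\Psi(u_{t_k})$ has the same mean as its counterpart for~$u'$. Therefore,
\[
\big|E\,\Phi(u_{t_0},\ldots,u_{t_k})\,F(u_{t_{k+1}})-E\,\Phi(u'_{t_0},\ldots,u'_{t_k})\,F(u'_{t_{k+1}})\big|\le2\varepsilon.
\]
Since $\varepsilon$ is arbitrary and the functionals \eqref{test} determine finite measures on $C(\R)$, the hypothesis extends to $k+1$. So all finite-dimensional distributions agree. By continuity of the paths, the laws agree.

\subsection{Proof of Proposition~\ref{propSharp}}
\label{appSharp}
From \eqref{mild}, we get $E\,u(t,x)=1$ and
\[
E\,u(T,x)^2=1+\int_0^T(4\pi s)^{-1/2}\,ds=1+\sqrt{T/\pi}.
\]
For the scheme, $E\,U_{k,i}\ge E\,U^*_{k,i}=1$. Let $\phi(x)=1-\kappa(1-\cos x)$ be the symbol of~$Q$. By \eqref{dmild} and Parseval's identity,
\[
E\,(U^*_{n,0})^2-1\ \ge\ \kappa h\sum_{j<n}|Q^j|_2^2\ =\ \frac{\kappa h}{4\pi}\int_{-\pi}^{\pi}\Big(\frac{1-\phi^{2n}}{1-\phi}+\frac{1-\phi^{2n}}{1+\phi}\Big)\,dx.
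\]
Since $0<1+\phi\le2$ and $\phi^{2n}\to0$ almost everywhere, the second summand contributes at least $\kappa h/4-o(h)$. By the identity $(1-\cos x)^{-1}=\sum_{k\in\Z}2(x+2\pi k)^{-2}$, the first one contributes
\[
\frac h{2\pi}\int_\R\frac{1-\phi(x)^{2n}}{x^2}\,dx\ =\ \frac h{2\pi}\int_\R\frac{1-e^{-n\kappa x^2}}{x^2}\,dx+o(h)\ =\ \sqrt{T/\pi}+o(h).
\]
For the first equality, we used $|\phi^{2n}-e^{-n\kappa x^2}|\le Cnx^4e^{-nx^2/C}$ near the origin, and dominated convergence elsewhere.

By Proposition~\ref{propOver}, $U^*_{n,0}\ge-D$ outside an event of probability $O(h^2)$. H\"older's inequality and Lemma~\ref{lemMom}(ii) with $p=8$ give
\[
E\,(U^*_{n,0})^2-E\,U_{n,0}^2\ \le\ D^2+Ch^{3/2}\ =\ o(h).
\]
This proves the first claim.

For the second claim, fix $\delta>0$ and put $N=h^{-\delta/4}$. Let $g_0$ be smooth with compact support, with $0\le g_0(z)\le z^2$ everywhere and $g_0(z)=z^2$ on $[0,1]$. Then $g(z)=g_0(z/N)$ is bounded in~$C^3$ uniformly in~$h$. Take $w\in C_c^\infty(\R)$ with $\int w=1$, so that $h\sum_iw(ih)=1+O(h^2)$. The functional $F(v)=\ip{g(v)}{w}$ is of the form \eqref{test}, with a fixed $f$ that equals the identity on the relevant bounded range.

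By Lemma~\ref{lemMom} with large~$p$, replacing $N^2g(z)$ by $z^2$ changes the expectations by $o(h)$. The law of $U_{n,i}$ does not depend on~$i$. So the first claim gives
\[
E\,F^h(U_n)-E\,F(u_T)\ \ge\ N^{-2}\big(\kappa h/4-o(h)\big)\ =\ \big(\kappa/4-o(1)\big)\,h^{1+\delta/2},
\]
which is incompatible with a bound $Ch^{1+\delta}$.

\end{document}
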